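\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Rea}{\mathop{\rm Re}}
\newcommand{\Pin}{\Pi_{\rm in}}
\newcommand{\Pout}{\Pi_{\rm out}}

\begin{document}

\title{Viscous shock waves of arbitrary strength\\
with nonintegrable initial data and rarefaction waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
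The nonlinear stability theory of large viscous shock waves is built for localized perturbations, and it does not allow for a rarefaction wave. We remove both restrictions. For strictly parabolic systems of conservation laws in one space dimension, we show that a spectrally stable Lax shock of {\it arbitrary strength}, superposed with weak rarefaction waves of the other families, is asymptotically stable up to a shift under perturbations that are small in $H^1$ only. For the barotropic Navier-Stokes equations, the same result holds for every viscous shock, with no spectral assumption. The proof adapts a method from the theory of initial boundary value problems: the initial data are carried by auxiliary Cauchy problems, whose traces at the shock are square integrable in time because no wave is glancing.
\end{abstract}
\bigskip

The following notation is in force in the whole article. The norm of $H^k(\R)$ is $|\cdot|_k$. Given a time $T>0$, the norm of $L^2(0,T;H^k(\R))$ is $\|\cdot\|_k$, and $\|\cdot\|:=\|\cdot\|_0$. Positive constants $c,C$ never depend on $T$, on the perturbation, or on the strength of the rarefaction waves. We set $\langle x\rangle:=(1+x^2)^{1/2}$. We fix a smooth even function $\phi\ge0$, supported in $[-1,1]$, nonincreasing on $\R^+$ and of integral $1$, and we let
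\[
\chi_+(x):=\int_{-\infty}^x\phi\,,\qquad \chi_-:=1-\chi_+\,.
\]

\section{Introduction}

We study the large time behavior of solutions to a system of $n$ viscous conservation laws
\begin{equation}\label{system}
\partial_tu+\partial_xf(u)=\partial_x\big(B(u)\,\partial_xu\big)\,,\qquad (t,x)\in\R^+\times\R\,,
\end{equation}
when the initial condition has different limits at $\pm\infty$. The solution is expected to approach the solution of the corresponding Riemann problem, each shock being replaced by a viscous profile.

Single waves are well understood. Weak shocks were treated in \cite{MN85,Goo,Liu,SX}, and weak rarefaction waves in \cite{MN86,SZ}. For shocks of arbitrary strength, spectral stability implies nonlinear stability \cite{ZH,KK,MaZ}, and the viscous shocks of barotropic gas dynamics are stable whatever their strength \cite{VY,HH}. All these results on shocks require a perturbation that is integrable, or that has a square integrable antiderivative. A rarefaction wave leaves an error that is too poorly localized for such methods. For this reason, the stability of a shock superposed with a rarefaction wave long remained open, see the survey \cite{Mat}. It was proved for the Navier-Stokes equations by Kang, Vasseur and Wang \cite{KVW1,KVW2} with the weighted relative entropy method of \cite{KV}. That method needs no integrability, but it uses the weakness of the shock in an essential way.

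Two questions are thus left. Is a spectrally stable shock of {\it arbitrary strength} stable under perturbations that are only small in $H^1$? Is it stable when rarefaction waves are present? As far as we know, both were open for systems, including for the barotropic Navier-Stokes equations. Theorems \ref{thm1} and \ref{thm2} below answer them positively, for Lax shocks and weak rarefaction waves.

Our starting point is Coulombel's work \cite{Cou} on finite difference schemes with boundary conditions, which builds on Sarason's \cite{Sar}. There, an estimate that is known for zero initial data is extended to $\ell^2$ data in two steps. The data are put in a Cauchy problem on the whole line. Then the trace of its solution on the boundary is shown to be square integrable in time, provided that no group velocity vanishes. Here the shock layer plays the role of the boundary, and spectral stability that of the Uniform Kreiss-Lopatinskii Condition. The traces yield $\dot\delta\in L^2(\R^+)$ for the position $\delta$ of the shock, and this is enough even though $\delta$ need not converge.

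We use this idea twice. At the linear level we follow \cite{Cou} closely. At the nonlinear level, the self-interaction of a wave that is merely in $L^2$ cannot be treated as a source term. We therefore put {\it all} far field nonlinear terms in the auxiliary Cauchy problems, and prove a nonlinear trace estimate for them. What is left has an antiderivative in $L^2$, though the perturbation itself has none.

Several tools are borrowed. The distribution of mass between the shift and the outgoing waves is a time dependent version of Liu's \cite{Liu}. The characteristic weights go back to Goodman \cite{Goo}, the interaction potential is a quadratic analogue of Glimm's \cite{Gli}, and the smooth rarefaction waves are in the spirit of \cite{MN86}. Resolvent estimates for viscous shocks appear in \cite{KK,MeZ}.

\section{Assumptions and main results}

The maps $f$ and $B$ are smooth. We consider a viscous shock which, after subtracting a multiple of $u$ from $f$, is stationary:
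\[
B(\bar u)\,\bar u'=f(\bar u)-f(u_-)\,,\qquad \bar u(\pm\infty)=u_\pm\,,\qquad [u]:=u_+-u_-\ne0\,.
\]
We write $A_\pm:=\dd f(u_\pm)$ and $B_\pm:=B(u_\pm)$.

\begin{assumption}[Non-glancing Lax shock]\label{A1}
The matrices $A_\pm$ have real, simple and nonzero eigenvalues $a_1^\pm<\dots<a_n^\pm$. For some index $\ell$, there holds $a_j^->0$ if and only if $j\ge\ell$, and $a_j^+>0$ if and only if $j>\ell$.
\end{assumption}

Let $\Pi_j^\pm$ be the spectral projectors of $A_\pm$. The index $j$ is {\it outgoing} on the side $\pm$ if $\pm a_j^\pm>0$, and {\it incoming} otherwise. The corresponding sums of projectors are $\Pout^\pm$ and $\Pin^\pm$, and $E^\pm$ is the range of $\Pout^\pm$. For $u$ near $u_\pm$, the eigenvalues of $\dd f(u)$ are denoted $a_j(u)$. The next assumption is that of Majda and Pego \cite{MP}.

\begin{assumption}[Dissipativity]\label{A2}
The eigenvalues of $B(u)$ have positive real part for $u$ in the closure of $\bar u(\R)$. For $\xi\in\R$, the eigenvalues of $-i\xi A_\pm-\xi^2B_\pm$ have real part at most $-c\,\xi^2$.
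\end{assumption}

It follows that the numbers $\beta_j^\pm$ defined by $\Pi_j^\pm B_\pm\Pi_j^\pm=\beta_j^\pm\,\Pi_j^\pm$ are positive, and that $B_\pm^{-1}A_\pm$ has no purely imaginary eigenvalue. Hence $\bar u-u_\pm$ and its derivatives are $O(\e^{-\eta|x|})$ at $\pm\infty$ for some $\eta>0$. We set $\bar B:=B(\bar u)$, $\bar A\,v:=\dd f(\bar u)\,v-(\dd B(\bar u)\,v)\,\bar u'$, and introduce the linearized operator and its integrated version:
\[
L\,v:=\partial_x(\bar B\,\partial_xv-\bar A\,v)\,,\qquad \cL\,W:=\bar B\,\partial_x^2W-\bar A\,\partial_xW\,,\qquad L\,\partial_x=\partial_x\,\cL\,.
\]

\begin{assumption}[Spectral stability]\label{A3}
{\rm (i)} The operator $L$ has no nonzero eigenvalue of nonnegative real part on $L^2(\R)$. {\rm (ii)} The bounded solutions to $\bar B\,w'=\bar A\,w$ are the multiples of $\bar u'$. {\rm (iii)} There holds $\R^n=\R\,[u]\oplus E^-\oplus E^+$.
\end{assumption}

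This is the usual Evans function condition \cite{ZH,ZS}, under which stability is known for localized perturbations.

Let us now describe the rarefaction waves. For $m\ne\ell$ we choose $\eps_m\ge0$, which is allowed to be nonzero only if the $m$-th field is genuinely nonlinear at $u_+$ (for $m>\ell$) or at $u_-$ (for $m<\ell$). The sum $\eps$ of the $\eps_m$'s is small. To the right of $u_+$ we place successive rarefaction waves of the families $\ell+1,\dots,n$, and to the left of $u_-$ rarefaction waves of the families $\ell-1,\dots,1$, so that $a_m$ increases by $\eps_m$ across the $m$-th wave. The resulting solution to the Riemann problem is $u_\pm+\rho_{\rm fan}(x/t)$ for $\pm x>0$.

To smooth it out, let $\sigma_m$ solve $\partial_t\sigma_m+\sigma_m\,\partial_x\sigma_m=0$, with limits at $\pm\infty$ equal to the values of $a_m$ on the two sides of the $m$-th wave, and with $\partial_x\sigma_m(0,x)=\eps_m\,\phi(x-4(m-\ell))$. The supports of the $\partial_x\sigma_m$'s, which we call the fans, are disjoint and lie in $\{|x|\ge3+ct\}$. Let $U^\pm=u_\pm+\rho^\pm$ be the function that equals $u_\pm$ for $\pm x\le3$, is locally constant outside the fans of the side $\pm$, and in the $m$-th such fan is the point of the $m$-th wave curve where $a_m=\sigma_m$. It is a smooth solution to $\partial_tU+\partial_xf(U)=0$. We set $\rho:=\rho^++\rho^-$.

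\begin{theorem}\label{thm1}
Let Assumptions \ref{A1}, \ref{A2} and \ref{A3} hold. There exist $\eps_0>0$ and $C>0$ with the following property. If $\eps+|v_0|_1\le\eps_0$, then the solution to \eqref{system} with initial condition $\bar u+\rho(0,\cdot)+v_0$ is global, and there is a ${\mathcal C}^1$ function $\delta$, with $\delta(0)=0$, such that
\begin{equation}\label{defv}
v(t,x):=u(t,x+\delta(t))-\bar u(x)-\rho(t,x)
\end{equation}
satisfies
\[
\sup_{t\ge0}|v(t)|_1^2+\int_0^{+\infty}\Big(|\partial_xv(t)|_0^2+\dot\delta(t)^2\Big)\,\dd t\le C\,\big(|v_0|_1^2+\eps^{1/2}\big)\,.
\]
As $t\to+\infty$, there holds $\dot\delta(t)\to0$, $\delta(t)/\sqrt t\to0$ and
\[
\sup_{x\in\R}\big|u(t,x)-\bar u(x-\delta(t))-\rho_{\rm fan}(x/t)\big|\longrightarrow0\,.
\]
\end{theorem}

The case $\eps=0$ is the stability of the shock alone in $H^1$. No entropy is assumed to exist.

Our second result deals with the barotropic Navier-Stokes equations in Lagrangian coordinates, written in a frame of speed $s$. The unknown $u=(\tau,{\sf w})$ consists of the specific volume and the velocity:
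\begin{equation}\label{NS}
(\partial_t-s\,\partial_x)\,\tau-\partial_x{\sf w}=0\,,\qquad
(\partial_t-s\,\partial_x)\,{\sf w}+\partial_xp(\tau)=\partial_x\big(\nu(\tau)\,\partial_x{\sf w}\big)\,.
\end{equation}

\begin{theorem}\label{thm2}
Let $p,\nu$ be smooth on $]0,+\infty[$, with $p'<0<p''$ and $\nu>0$. Let $\bar u$ be any viscous $2$-shock of \eqref{NS}, that is, $0<\tau_-<\tau_+$ are arbitrary, $s=(-[p]/[\tau])^{1/2}$ and $[{\sf w}]=-s\,[\tau]$. Then the conclusion of Theorem \ref{thm1} holds, $\rho$ being a $1$-rarefaction wave.
\end{theorem}

The case of a $1$-shock follows by changing $(x,{\sf w})$ into $(-x,-{\sf w})$. In both Theorems, $\eps_0$ depends on the shock. Theorem \ref{thm2} therefore complements \cite{KVW1}, where the thresholds are uniform among weak shocks. We do not treat contact waves, additional shocks, or heat conducting fluids.

Theorem \ref{thm1} is proved in Section \ref{sec3}, up to a linear estimate that is the subject of Section \ref{sec4}. The few changes needed for Theorem \ref{thm2} are made in Section \ref{sec5}.

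\section{Proof of Theorem \ref{thm1}}\label{sec3}

We let $v^\flat$ denote the components of $v$ on which $B$ acts\footnote{Thus $v^\flat=v$ here, while $v^\flat$ is the velocity in Section \ref{sec5}.}. By the classical local theory \cite{Ama}, the solution exists on some interval $[0,T]$, with $u-\bar u-\rho\in{\mathcal C}([0,T];H^1)$ and $\partial_x^2u^\flat\in L^2$. It can be continued as long as it stays $H^1$-close to a translate of $\bar u+\rho(t)$.

\begin{lemma}\label{lemrho}
The function $|\partial_x\rho|$ is comparable to $\sum_m\partial_x\sigma_m$. For all $t$, the $L^\infty$ norm of $\rho(t)$ and the $L^1\cap H^1$ norm of $\partial_x\rho(t)$ are $O(\eps)$. The function $|\partial_x^2\rho|+|\partial_x\rho|^2$ is $O(\eps^{1/2})$ in $L^2_{t,x}$ and $O(\eps^{1/4})$ in $L^{4/3}_tL^1_x$.
\end{lemma}

\begin{proof}
Let $b:=\partial_x\sigma_m(0,\cdot)$ and $J:=1+t\,b(x_0)$. Along the characteristic issued from $x_0$, we have $\partial_x\sigma_m=b/J$, $\partial_x^2\sigma_m=b'/J^3$ and $\dd x=J\,\dd x_0$. Thus $\partial_x\sigma_m\le C\min(\eps,1/t)$. Since $\partial_x\sigma_m$ first increases and then decreases, the same bound holds for $\int|\partial_x^2\sigma_m|\,\dd x$. Finally $\iint(\partial_x^2\sigma_m)^2=\int b'^2/(4b)\le C\eps$, because $\phi'^2\le C\phi$. All the claims follow.
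\end{proof}

\subsection{Reduction to two Cauchy problems}

Whatever the function $\delta$, the perturbation \eqref{defv} satisfies
\begin{equation}\label{eqv}
(\partial_t-L)\,v=\dot\delta\,\bar u'+\partial_x\cH\,,
\end{equation}
where, with ${\sf u}:=\bar u+\rho+v$,
\[
\cH:=\dot\delta\,(\rho+v)-f({\sf u})+f(\bar u)+\sum_\pm\big(f(U^\pm)-f(u_\pm)\big)+B({\sf u})\,\partial_x{\sf u}-\bar B\,\bar u'-\bar B\,\partial_xv+\bar A\,v\,.
\]
Let $\zeta_\pm$ be smooth cut-off functions, equal to $0$ for $\pm x\le2$ and to $1$ for $\pm x\ge3$. We set $\cH^\pm:=\zeta_\pm\cH$ and $\cH^0:=\cH-\cH^+-\cH^-$. We also introduce the matrices
\[
D_\pm:=\sum_j\beta_j^\pm\,\Pi_j^\pm\,,\qquad N_\pm:=\sum_{j\ne k}\frac{\Pi_j^\pm B_\pm\Pi_k^\pm}{a_j^\pm-a_k^\pm}\,,\qquad\text{so that}\quad A_\pm N_\pm-N_\pm A_\pm=B_\pm-D_\pm\,.
\]
The far field terms $\cM^\pm:=\phi*(\cH^\pm-N_\pm\,\partial_x\cH^\pm)$ are supported in $\{\pm x\ge1\}$. They are incorporated, together with the initial condition, in two Cauchy problems on the whole line:
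\begin{equation}\label{eqV}
\begin{cases}
\partial_tV^\pm+A_\pm\,\partial_xV^\pm-D_\pm\,\partial_x^2V^\pm=\partial_x\cM^\pm+\phi(x)\,g^\pm(t)\,,\\
V^\pm(0)=(\Pin^\pm+\chi_\pm\,\Pout^\pm)\,(\phi*v_0)\,.
\end{cases}
\end{equation}
The vectors $g^\pm(t)\in E^\pm$ and the speed $\dot\delta(t)$ are determined by the {\it incoming traces}, through a linearized Rankine-Hugoniot relation:
\begin{equation}\label{RH}
\dot\delta\,[u]-g^+-g^-=\sum_\pm\int_\R(\chi_\pm'\,A_\pm+\chi_\pm''\,D_\pm)\,\Pin^\pm V^\pm\,\dd x\,.
\end{equation}
By Assumption \ref{A3} (iii), this has a unique solution, and
\begin{equation}\label{boundg}
|\dot\delta|^2+|g^+|^2+|g^-|^2\le C\sum_\pm\int_{-1}^1|\Pin^\pm V^\pm|^2\,\dd x\,.
\end{equation}

The function $u$ being given, \eqref{eqV}-\eqref{RH} is a semilinear evolution equation for $(V^\pm,\delta)$. Thanks to the convolution, $\partial_x\cM^\pm\in H^2$ is a locally Lipschitz function of $(\delta,\dot\delta)$, with a constant that is square integrable in time. Picard iteration thus gives a solution with $V^\pm\in{\mathcal C}([0,T];H^2)\cap L^2(0,T;H^3)$, which persists as long as $u$ exists and $V^\pm$ stays bounded in $H^2$.

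We cut off the incoming waves once they have reached the shock, and decompose
\[
v=\Theta^++\Theta^-+z\,,\qquad \Theta^\pm:=(\chi_\pm\,\Pin^\pm+\Pout^\pm)\,V^\pm\,.
\]
Then $z(0)=v_0-\phi*v_0$, and
\begin{align}
&\partial_t\Theta^\pm+A_\pm\,\partial_x\Theta^\pm-D_\pm\,\partial_x^2\Theta^\pm=\partial_x\cM^\pm+S^\pm\,,\label{eqTheta}\\
&S^\pm:=\phi\,g^\pm+(\chi_\pm'A_\pm-\chi_\pm''D_\pm-2\,\chi_\pm'D_\pm\,\partial_x)\,\Pin^\pm V^\pm\,.\notag
\end{align}
Equation \eqref{RH} says exactly that $\dot\delta\,\bar u'-S^+-S^-$ has zero integral.

We fix $\theta\in\,]0,\eta]$ such that $16\,\theta\,\beta_j^\pm\le|a_j^\pm|$ for all $j$, and define
\begin{align*}
\cX&:=\sum_\pm\Big\{\sup_{[0,T]}|V^\pm|_2+\|\partial_xV^\pm\|_2+\big\|(\e^{-\theta|x|}+|\partial_x\rho^\pm|)^{1/2}\,V^\pm\big\|\\
&\hspace{4cm}+\big\|{\bf 1}_{\pm x\le0}\,\e^{\theta|x|/2}\,\Pout^\pm(V^\pm,\partial_xV^\pm)\big\|\Big\}\,,\\
\cZ&:=\sup_{[0,T]}|z|_1+\|z\|_1+\|\partial_x^2z^\flat\|\,,\qquad\qquad \mu:=\cX+\cZ+\eps^{1/4}\,.
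\end{align*}
The last term in $\cX$ is finite, because $\Pout^\pm V^\pm$ solves decoupled heat equations with drift whose data are supported in $\{\pm x\ge-1\}$. {\it From now on we assume that $\mu$ is less than a small constant $\mu_0$.} We have $\|\dot\delta\|_{L^2}+\|g^\pm\|_{L^2}\le C\cX$ by \eqref{boundg}. Since $v-V^\pm=z+\Pout^\mp V^\mp$ for $\pm x\ge1$, we also have
\begin{equation}\label{boundv}
\sup_{[0,T]}|v|_1+\|\partial_xv\|+\|\partial_x^2v^\flat\|+\big\|(\e^{-\theta|x|}+|\partial_x\rho|)^{1/2}\,v\big\|+\big\|{\bf 1}_{\pm x\ge1}(v-V^\pm)\big\|\le C\mu\,.
\end{equation}
Observe that $v$ itself is not controlled in $L^2_{t,x}$.

\begin{lemma}\label{lemH}
Let $\cK^\pm:=\dot\delta\,\rho^\pm+B(U^\pm)\,\partial_x\rho^\pm-\zeta_\pm\big(f(U^\pm+v)-f(U^\pm)-A_\pm v\big)$. Then
\[
\|\cH^0\|_1+\|\partial_x\cH^\pm\|+\|\partial_x\cM^\pm\|_1+\|\cM^\pm-\cK^\pm\|\le C\mu^2\,.
\]
\end{lemma}

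\begin{proof}
The function $\cH^\pm-\cK^\pm$ is the product of $\zeta_\pm$ with
\begin{multline*}
\dot\delta\,v-\big(f({\sf u})-f(\bar u)-\dd f(\bar u)\,v\big)+\big(f(U^\pm+v)-f(u_\pm)-A_\pm v\big)\\
+\big(B({\sf u})-\bar B-\dd B(\bar u)\,v\big)\,\bar u'+\big(B({\sf u})-\bar B\big)\,\partial_xv+\big(B({\sf u})-B(U^\pm)\big)\,\partial_x\rho\,,
\end{multline*}
and $\rho$ vanishes on the support of $\cH^0$. By Taylor's formula, $\cH^0$, $\partial_x\cH^0$, $\cH^\pm-\cK^\pm$ and $\partial_x\cH^\pm$ are bounded by a constant times
\begin{multline*}
|\dot\delta|\,\big(|v|+|\partial_xv|+|\partial_x\rho|\big)+(\eps+|v|)\,\big(|\partial_xv|+|\partial_x^2v^\flat|\big)+|\partial_xv|\,|\partial_xv^\flat|+|\partial_x\rho|\,|v|\\
+|\partial_x^2\rho|+|\partial_x\rho|^2+\e^{-\eta|x|}\,\big(|\rho|+|\partial_x\rho|+|v|^2\big)\,.
\end{multline*}
Each term is $O(\mu^2)$ in $L^2_{t,x}$, by \eqref{boundv}, Lemma \ref{lemrho}, and the vanishing of $\rho$ for $|x|\le ct$. The bounds on $\cM^\pm$ follow, since $|h-\phi*h|_0\le C\,|\partial_xh|_0$.
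\end{proof}

The proof of Theorem \ref{thm1} rests on two estimates. The first one is the nonlinear trace estimate.

\begin{proposition}\label{prop1}
If $\mu_0$ is small enough, then $\cX^2\le C\,(|v_0|_1^2+\eps^{1/4}\mu+\mu^3)$.
\end{proposition}

\noindent The second one is linear, and is proved in Section \ref{sec4}.

\begin{proposition}\label{prop2}
If $W\in{\mathcal C}([0,T];H^2)$ satisfies $(\partial_t-\cL)\,W=\Sigma$ with $\Sigma=G+\partial_xF$, then
\[
\|\partial_xW\|\le C\,\big(|W(0)|_1+\|\langle x\rangle^2G\|+\|F\|+\|\Sigma\|_1\big)\,.
\]
\end{proposition}

\subsection{Proof of the nonlinear trace estimate}

\subsubsection{A local energy identity for each wave}

We work on one side and drop the superscript $\pm$. Let $R(U)$ be a smooth matrix of eigenvectors of $\dd f(U)$, and write $V=R(U)\,y$. We let $a$ and $\beta$ denote the diagonal matrices with entries $a_j(U)$ and $\beta_j$. Since $U=u_\pm$ where $\zeta\ne1$, we have
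\[
\zeta\,\big(f(U+v)-f(U)-A_\pm v\big)=(\dd f(U)-A_\pm)\,v+\tfrac12\,\zeta\,\dd^2f(U)(v,v)+O(\zeta\,|v|^3)\,.
\]
Here $\|\,|v|^3\|\le C\sup|v|_0^2\,\|\partial_xv\|\le C\mu^3$. By \eqref{boundv}, replacing $v$ by $V$ in the first two terms makes an $O(\mu^2)$ error in $L^2_{t,x}$. So does replacing $D\,\partial_xV$ by $R\,\beta\,\partial_xy$. By Lemma \ref{lemH}, \eqref{eqV} therefore reads
\[
\partial_t(R\,y)+\partial_x\Big(R\,\big(a\,y+\zeta\,q(y,y)-\beta\,\partial_xy-{\sf f}\big)\Big)=\dot\delta\,\partial_x\rho+\partial_x\big(B(U)\,\partial_x\rho\big)+\phi\,g\,,
\]
where $q$ is a quadratic map that depends smoothly on $U$, and ${\sf f}$ is supported in $\{\pm x\ge1\}$ with $\|{\sf f}\|\le C\mu^2$. We multiply by $R^{-1}$ and get
\begin{equation}\label{eqy}
\partial_ty_j+\partial_x\big(a_j\,y_j+\zeta\,q_j(y,y)-\beta_j\,\partial_xy_j-{\sf f}_j\big)=\Gamma_j+\phi\,g_j+{\sf k}_j\,.
\end{equation}
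Here $g_j=0$ for incoming $j$, and $\Gamma:=-R^{-1}(\partial_tR+(\partial_xR)\,a)\,y$ is supported in the fans. In the $m$-th fan we have $(\partial_t+a_m\partial_x)\,U=0$, so $\Gamma$ does not involve $y_m$:
\begin{equation}\label{Gamma}
|\Gamma|\le C\,\partial_x\sigma_m\sum_{k\ne m}|y_k|\,.
\end{equation}
The remainder satisfies $|{\sf k}|\le C\,|\partial_x\rho|\,(|y|^2+|\partial_xy|+|{\sf f}|+|\dot\delta|+|\partial_x\rho|)+C\,|\partial_x^2\rho|$. We use Lemma \ref{lemrho} and the bounds
\[
\iint|\dot\delta|\,|\partial_x\rho|\,|y|\le C\eps^{1/2}\,\|\dot\delta\|_{L^2}\,\big\||\partial_x\rho|^{1/2}y\big\|\,,\qquad
\|y\|_{L^4_tL^\infty_x}^2\le C\sup|y|_0\,\|\partial_xy\|\,,
\]
to obtain $\iint|y|\,|{\sf k}|\le C\,(\mu^3+\eps^{1/4}\mu)$.

Let us multiply \eqref{eqy} by $2\,y_j$. Up to a derivative, the quadratic flux contributes a sum of terms $b\,y_k\,y_l\,\partial_xy_j$, where $b$ is bounded and $|\partial_xb|\le C(|\zeta'|+|\partial_x\rho|)$. If $k\ne l$, such a term contains a product of two different waves. If $k=l$, we write
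\[
y_j^2\,\partial_xy_j=\partial_x(y_j^3/3)\,,\qquad y_k^2\,\partial_xy_j=\partial_x(y_k^2\,y_j)-2\,y_j\,y_k\,\partial_xy_k\quad(k\ne j)\,,
\]
and we note that $\iint|\partial_xb|\,|y|^3\le C\mu^3$. Setting $\cI:=\sum_{k\ne l}\|y_k\,y_l\|$, we end up with
\begin{multline}\label{local}
\partial_t(y_j^2)+\partial_x\big(a_j\,y_j^2-2\,\beta_j\,y_j\,\partial_xy_j-y_j\,h_j\big)+2\,\beta_j\,(\partial_xy_j)^2\\
=-(\partial_xa_j)\,y_j^2+2\,y_j\,\Gamma_j+2\,\phi\,g_j\,y_j+e_j\,,
\end{multline}
where $h_j$ and $e_j$ are supported in $\{\pm x\ge1\}$ and
\begin{equation}\label{he}
|h_j|\le C\,(|{\sf f}|+|y|^2)\,,\qquad \iint|e_j|\le C\,(\mu^3+\eps^{1/4}\mu+\mu\,\cI)\,.
\end{equation}

\subsubsection{Bounding the interactions}

We claim that
\begin{equation}\label{interaction}
\cI\le C\mu^2\,.
\end{equation}
Write \eqref{local} as $\partial_t(y_j^2)+\partial_x\Phi_j={\sf r}_j$. The $L^1_{t,x}$ norm of ${\sf r}_j$ is $O(\mu^2+\mu\,\cI)$. For $i>j$, the potential
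\[
Q(t):=\iint_{x<x'}y_i^2(t,x)\,y_j^2(t,x')\,\dd x\,\dd x'
\]
is $O(\mu^4)$ and satisfies
\[
Q'(t)\le\int\big(y_i^2\,\Phi_j-y_j^2\,\Phi_i\big)\,\dd x+C\mu^2\int\big(|{\sf r}_i|+|{\sf r}_j|\big)\,\dd x\,.
\]
Every term in $\Phi_j$ contains the factor $y_j$, and $a_i-a_j\ge c$. The first integrand is therefore at most
\[
-c\,y_i^2\,y_j^2+C\,|y_i\,y_j|\,|y|\,\big(|\partial_xy|+|{\sf f}|+|y|^2\big)\,.
\]
The $L^2_{t,x}$ norm of $|y|\,(|\partial_xy|+|{\sf f}|+|y|^2)$ is $O(\mu^2)$. Integrating in time and summing over $i>j$ gives $\cI^2\le C\mu^4+C\mu^2\,\cI$, whence \eqref{interaction}.

\subsubsection{The weighted estimate}

The bound \eqref{interaction} allows us to give a different weight to each wave. With two large constants $M$ and $K$ to be chosen, we set on the side $\pm$:
\[
\omega_j:=\begin{cases}1+\e^{\mp\theta x}&\text{for outgoing }j\,,\\ M\,\big(1+(1+\e^{\mp\theta x})^{-1}\big)&\text{for incoming }j\,,\end{cases}
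\qquad
w_j:=\omega_j\exp\Big(-K\sum_{m\ne j}{\rm sgn}(j-m)\,(\sigma_m-a_m^\pm)\Big),
\]
where $m$ runs through the fans of that side. If $K\eps\le1$, then $w_j$ is comparable to $\omega_j$ uniformly in $M,K$. We have $|\omega_j'|\le\theta\,\omega_j$ and $a_j\,\omega_j'\le-|a_j^\pm|\,|\omega_j'|/2$, which is where we use that no speed vanishes. Moreover $(\partial_t+a_j\partial_x)\,\sigma_m=(a_j-a_m)\,\partial_x\sigma_m$. By the choice of $\theta$, we get
\begin{equation}\label{weight}
(\partial_t+a_j\,\partial_x)\,w_j+\beta_j\,\frac{(\partial_xw_j)^2}{w_j}\le-c\,|\omega_j'|-w_j\sum_m\big(c\,K\,{\bf 1}_{m\ne j}-CK^2\eps\big)\,\partial_x\sigma_m\,.
\end{equation}

We multiply \eqref{local} by $w_j$, integrate, and sum over $j$ and over the two sides. The term $2\,\beta_j\,(\partial_xw_j)\,y_j\,\partial_xy_j$ is bounded by half of the dissipation plus $\beta_j\,y_j^2\,(\partial_xw_j)^2/w_j$, so \eqref{weight} applies. Three groups of terms remain.

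\begin{itemize}
\item The terms $2\,w_j\,\phi\,g_j\,y_j$ occur only for outgoing $j$. Their integral is at most half of the corresponding $c\int|\omega_j'|\,y_j^2$, plus $C\,|g|^2$ with $C$ independent of $M,K$. For incoming $j$ we have $|\omega_j'|\ge c\,M\,\e^{-\theta|x|}$. By \eqref{boundg}, we can fix $M$ so large that $C\,|g|^2$ is absorbed.

\item In the $m$-th fan, there holds $\partial_xa_m=\partial_x\sigma_m$ and $|\partial_xa_j|\le C\,\partial_x\sigma_m$. By \eqref{Gamma} and \eqref{weight}, the terms that carry the factor $\partial_x\sigma_m$ add up to at most
\[
\partial_x\sigma_m\,\Big(-c\,y_m^2-c\,K\sum_{k\ne m}y_k^2+CM\,|y|\sum_{k\ne m}|y_k|+CMK^2\eps\,|y|^2\Big)\,.
\]
We fix $K$ large, and then take $\eps$ small, so that this is at most $-c\,\partial_x\sigma_m\,|y|^2$.

\item On the support of $e_j$ and $h_j$, the weight $w_j$ is bounded and $|\partial_xw_j|\le C(\e^{-\theta|x|}+|\partial_x\rho|)$. By \eqref{he} and \eqref{interaction}, the terms $w_j\,e_j$ and $(\partial_xw_j)\,y_j\,h_j$ contribute $O(\mu^3+\eps^{1/4}\mu)$.
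\end{itemize}
The initial energy is $O(|v_0|_0^2)$, because the outgoing data vanish for $\pm x\le-1$. We have thus obtained
\[
\sum_{\pm,j}\Big\{\sup_{[0,T]}\int\omega_j\,y_j^2+\iint\omega_j\,(\partial_xy_j)^2+\iint\big(|\omega_j'|+|\partial_x\rho^\pm|\big)\,y_j^2\Big\}\le C\,\big(|v_0|_0^2+\eps^{1/4}\mu+\mu^3\big)\,.
\]
This controls $\|g^\pm\|_{L^2}$ and all the terms in $\cX$ except for the higher order derivatives. For the latter, we write \eqref{eqV} in a basis of eigenvectors of $A_\pm$ and use the standard energy estimate for the heat equation:
\[
\sup_{[0,T]}|\partial_xV^\pm|_1+\|\partial_x^2V^\pm\|_1\le C\,\big(|v_0|_1+\|\partial_x\cM^\pm\|_1+\|g^\pm\|_{L^2}\big)\,.
\]
Together with Lemma \ref{lemH}, this proves Proposition \ref{prop1}.

\subsection{The remainder}

\begin{lemma}\label{lemz}
There holds $\|z\|\le C\,(|v_0|_1+\cX+\mu^2)$.
\end{lemma}

\begin{proof}
Let $G_0$ be the antiderivative of $\dot\delta\,\bar u'-S^+-S^-$ that vanishes at $-\infty$. By \eqref{RH} it decays exponentially at both ends, and $\|\langle x\rangle^2G_0\|+\|G_0\|_1\le C\cX$. Equations \eqref{eqv} and \eqref{eqTheta} give
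\[
(\partial_t-L)\,z=\partial_x\Big\{G_0+\cH-\sum_\pm\big(\cM^\pm+(\bar A-A_\pm)\,\Theta^\pm+(D_\pm-\bar B)\,\partial_x\Theta^\pm\big)\Big\}\,.
\]
The last term is not localized, and is removed with the help of $N_\pm$. Indeed, \eqref{eqTheta} gives
\begin{multline*}
(\partial_t-\cL)(N_\pm\Theta^\pm)=N_\pm\,(\partial_x\cM^\pm+S^\pm)+(B_\pm-D_\pm)\,\partial_x\Theta^\pm\\
+(\bar A-A_\pm)\,N_\pm\,\partial_x\Theta^\pm+(N_\pm D_\pm-\bar B\,N_\pm)\,\partial_x^2\Theta^\pm\,.
\end{multline*}
Since $\phi$ is even, there is a compactly supported Lipschitz function $\phi_2$ such that $h-\phi*h=\phi_2*\partial_x^2h$ for all $h$. The definition of $\cM^\pm$ was made so that
\[
\cH^\pm-\cM^\pm-N_\pm\,\partial_x\cM^\pm=\partial_x\big((\phi_2+N_\pm^2\,\phi)*\partial_x\cH^\pm\big)\,.
\]
Consequently $w:=z-\sum_\pm N_\pm\,\partial_x\Theta^\pm$ satisfies $(\partial_t-L)\,w=\partial_x\Sigma$, where $\Sigma=G+\partial_xF$ and
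\begin{align*}
F&:=\sum_\pm\Big\{(\phi_2+N_\pm^2\,\phi)*\partial_x\cH^\pm+(\bar B\,N_\pm-N_\pm D_\pm)\,\partial_x\Theta^\pm\Big\}\,,\\
G&:=G_0+\cH^0+\sum_\pm\Big\{(A_\pm-\bar A)\,(\Theta^\pm+N_\pm\,\partial_x\Theta^\pm)+(\bar B-B_\pm-\bar B'N_\pm)\,\partial_x\Theta^\pm-N_\pm S^\pm\Big\}\,.
\end{align*}
For $\pm x\ge-1$, the coefficients of $\Theta^\pm$ and $\partial_x\Theta^\pm$ in $G$ are $O(\e^{-\eta|x|})$. For $\pm x\le-1$ we have $\Theta^\pm=\Pout^\pm V^\pm$, which $\cX$ controls with an exponential weight. Lemma \ref{lemH} thus gives
\[
\|\langle x\rangle^2G\|+\|F\|+\|\Sigma\|_1\le C\,(\cX+\mu^2)\,.
\]
We now define
\[
W(0):=\phi_2*v_0'-\sum_\pm N_\pm\,\Theta^\pm(0)\,,\qquad W(t):=W(0)+\int_0^t\big(\bar B\,\partial_xw-\bar A\,w+\Sigma\big)\,.
\]
Then $\partial_xW=w$, because both sides have the same initial value and the same time derivative. Hence $W\in{\mathcal C}([0,T];H^2)$, $(\partial_t-\cL)\,W=\Sigma$ and $|W(0)|_1\le C\,|v_0|_1$. Proposition \ref{prop2} bounds $\|w\|$, and therefore $\|z\|$.
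\end{proof}

\begin{lemma}\label{lemreg}
There holds $\cZ+\|\partial_tz\|\le C\,(|v_0|_1+\|z\|+\cX+\mu^2)$.
\end{lemma}

\begin{proof}
By \eqref{eqTheta} and Lemma \ref{lemH}, we have
\begin{equation}\label{LTheta}
\|(\partial_t-L)\,\Theta^\pm\|_1\le C\,(\cX+\mu^2)\,,\qquad\text{and so}\qquad \|(\partial_t-L)\,z\|\le C\,(\cX+\mu^2)\,.
\end{equation}
Let ${\mathbb S}(x)$ be the symmetric positive definite solution to ${\mathbb S}\,\bar B+\bar B^T\,{\mathbb S}=I$. Multiplying the equation for $z$ by $-\partial_x({\mathbb S}\,\partial_xz)$ gives
\[
\sup|\partial_xz|_0+\|\partial_x^2z\|\le C\,(|v_0|_1+\|z\|_1+\cX+\mu^2)\,.
\]
We conclude with $\|\partial_xz\|^2\le\|z\|\,\|\partial_x^2z\|$ and $\sup|z|_0^2\le|z(0)|_0^2+2\,\|z\|\,\|\partial_tz\|$.
\end{proof}

\subsection{Conclusion}

Proposition \ref{prop1} and Lemmas \ref{lemz} and \ref{lemreg} give $\mu^2\le C\,(|v_0|_1^2+\eps^{1/2}+\eps^{1/4}\mu+\mu^3)$. For $\mu_0$ small enough, we have therefore shown that
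\[
\mu\le\mu_0\quad\Longrightarrow\quad\mu\le C\,\big(|v_0|_1+\eps^{1/4}\big)\,.
\]
The quantity $\mu$ is continuous in $T$, and is $O(|v_0|_1+\eps^{1/4})$ at $T=0$. If $\eps_0$ is small, the last bound thus holds as long as $(u,V^\pm,\delta)$ exists. The solution is then global, and the estimate of Theorem \ref{thm1} follows from \eqref{boundv} and \eqref{boundg}.

The functions $z$, $\partial_tz$, $\partial_xV^\pm$ and $\partial_t\partial_xV^\pm$ belong to $L^2(\R^+\times\R)$. Hence $|z(t)|_0$ and $|\partial_xV^\pm(t)|_0$ tend to zero. As $z$ and $V^\pm$ are bounded in $H^1$, they tend to zero uniformly, and so do $v$ and $\dot\delta$. The property $\dot\delta\in L^2$ implies $\delta=o(\sqrt t)$. Finally, $\sigma_m(t,x)=(x-x_0)/t$ in the $m$-th fan with $x_0$ bounded, so $\rho(t,x-\delta(t))-\rho_{\rm fan}(x/t)$ tends to zero uniformly. This proves Theorem \ref{thm1}.

\section{Proof of Proposition \ref{prop2}. The linearized problem with nonzero initial data}\label{sec4}

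Under Assumptions \ref{A1}, \ref{A2} and \ref{A3}, the term $\|\Sigma\|_1$ is not needed in the estimate.

\subsection{The trace estimate for the Cauchy problem}

We use Carlson's Lemma \cite{Car} in the form recalled in \cite[Section 3.3]{Cou}. Let $\widehat h$ be the Laplace transform of $h\in L^2(\R^+)$, and let ${\mathcal C}$ be a smooth arc in the open right half-plane. Then
\begin{equation}\label{carlson}
\int_{\mathcal C}|\widehat h(\lambda)|^2\,|\dd\lambda|\le\frac1\pi\int_\R|\widehat h(i\omega)|^2\,{\rm Var}(\omega)\,\dd\omega\,,
\end{equation}
where ${\rm Var}(\omega)$ is the total variation of the argument of $\lambda-i\omega$ along ${\mathcal C}$.

\begin{lemma}\label{lemtrace}
The solution to $\partial_tZ+A_\pm\,\partial_xZ=B_\pm\,\partial_x^2Z$ with $Z(0)=Z_0$ satisfies
\[
\|\partial_xZ\|+\sup_{x\in\R}\|Z(\cdot,x)\|_{L^2(\R^+)}\le C\,|Z_0|_0\,.
\]
\end{lemma}

\begin{proof}
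We drop the index $\pm$. For $|\xi|\le\xi_0$ small, the matrix $i\xi A+\xi^2B$ is smoothly diagonalizable, with eigenvalues $\lambda_j(\xi)=i\,a_j\,\xi+\beta_j\,\xi^2+O(\xi^3)$. Together with Assumption \ref{A2}, this gives $|\exp(-t\,(i\xi A+\xi^2B))|\le C\,\e^{-c\,\xi^2t}$ for all $\xi$. The bound on $\partial_xZ$ follows. Moreover, the part of $Z$ with frequencies $|\xi|\ge\xi_0$ is bounded in $L^2(\R^+;H^1)$, so its traces are bounded.

For the low frequency part, we test $Z(\cdot,x)$ against $h\in L^2(\R^+)$ and apply the Cauchy-Schwarz inequality in $\xi$. It then suffices to show that
\[
\int_{|\xi|<\xi_0}\big|\widehat h(\lambda_j(\xi))\big|^2\,\dd\xi\le C\,\|h\|_{L^2}^2\,.
\]
As $a_j\ne0$, $|\lambda_j'|$ is bounded from below. As $\beta_j\ne0$, the two arcs $\{\lambda_j(\xi),\ 0<\pm\xi<\xi_0\}$ are convex for small $\xi_0$. Along them ${\rm Var}\le2\pi$, and \eqref{carlson} gives the claim.
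\end{proof}

Let $Z^\pm$ be the solutions of Lemma \ref{lemtrace} with $Z_0=W(0)$. Then
\[
(\partial_t-\cL)(\chi_\pm Z^\pm)=\partial_x\big(\chi_\pm\,(B_\pm-\bar B)\,\partial_xZ^\pm\big)+O\big(\e^{-\eta|x|}\,(|Z^\pm|+|\partial_xZ^\pm|)\big)\,.
\]
By Lemma \ref{lemtrace}, subtracting $\chi_+Z^++\chi_-Z^-$ from $W$ reduces Proposition \ref{prop2} to zero initial data. We extend $F$ and $G$ by zero for $t>T$, and note that $\|G(t)\|_{L^1}\le C\,|\langle x\rangle^2G(t)|_0$. By the Paley-Wiener Theorem, it only remains to prove the following result.

\subsection{The resolvent equation}

\begin{lemma}
For $\Rea\lambda>0$, the operator $\lambda-\cL$ is an isomorphism from $H^1$ to $H^{-1}$. If $(\lambda-\cL)\,W=G+F'$, then $|W'|_0\le C\,{\mathcal N}$, where ${\mathcal N}:=\|G\|_{L^1}+|F|_0$ and $C$ does not depend on $\lambda$.
\end{lemma}

\begin{proof}
For large $|\lambda|$, we test the equation against ${\mathbb S}\,W$, with ${\mathbb S}$ as in Lemma \ref{lemreg}, and take real and imaginary parts. This gives $|W|_1\le C\,|G+F'|_{-1}$ and the invertibility. By compactness, it remains to argue near each $\lambda_0$ with $\Rea\lambda_0\ge0$. The vector $X:=(W,\bar B\,W'+F)$ solves
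\[
X'=\A(x,\lambda)\,X+{\mathbb F}\,,\qquad
\A:=\begin{pmatrix}0&\bar B^{-1}\\ \lambda\,I&(\bar A+\bar B')\,\bar B^{-1}\end{pmatrix},\qquad
{\mathbb F}:=-\A(x,0)\begin{pmatrix}0\\F\end{pmatrix}-\begin{pmatrix}0\\G\end{pmatrix}.
\]
The matrix $\A$ converges exponentially to $\A_\pm(\lambda)$ at $\pm\infty$. We apply the conjugation Lemma of \cite{MeZ}. For $\lambda$ near $\lambda_0$ and $\pm x\ge0$, it provides matrices $P_\pm(x,\lambda)=I+O(\e^{-c|x|})$, continuous in $\lambda$ and with bounded inverses, such that $Y:=P_\pm^{-1}X$ solves $Y'=\A_\pm(\lambda)\,Y+P_\pm^{-1}{\mathbb F}$.

$\bullet$ \underline{Case $\lambda_0\ne0$}. By Assumption \ref{A2}, $\A_\pm(\lambda_0)$ has no purely imaginary eigenvalue. Let ${\mathbb E}_\pm(\lambda)$ be the space of values at $x=0$ of the solutions to $X'=\A X$ that decay at $\pm\infty$. By Duhamel's formula, $X(0)$ is within distance $C\,\|{\mathbb F}\|_{L^1+L^2}$ of both ${\mathbb E}_+(\lambda)$ and ${\mathbb E}_-(\lambda)$. These spaces intersect trivially at $\lambda_0$, for otherwise the derivative of a decaying solution would be an eigenfunction of $L$. Hence $|X(0)|+|X|_0\le C\,\|{\mathbb F}\|_{L^1+L^2}$. This gives the estimate, and also $|W|_1\le C\,|G+F'|_{-1}$. Invertibility on $\{\Rea\lambda>0\}$ follows by the method of continuity.

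$\bullet$ \underline{Case $\lambda_0=0$}. The matrix $\A_\pm(0)$ has the kernel $\C^n\times\{0\}$, and it is hyperbolic on its range, which is a supplementary space. For small $\lambda$, $\A_\pm(\lambda)$ thus splits into a hyperbolic block and $n$ slow modes. Dropping the index $\pm$, the slow eigenvalues are
\[
\kappa_j(\lambda)=-\lambda/a_j+\beta_j\,\lambda^2/a_j^3+O(\lambda^3)\,,\qquad\text{so that}\quad -a_j\Rea\kappa_j\ge c\,|\lambda|^2\quad\text{for }\Rea\lambda\ge0\,.
\]
The slow eigenvectors are $(r_j,0)+O(\lambda)$, where $r_j$ spans the range of $\Pi_j$. In particular, the slow modes that decay at $\pm\infty$ are the outgoing ones, and ${\mathbb E}_\pm(\lambda)$ has a limit ${\mathbb E}_\pm(0)$ at $\lambda=0$.

Up to an $O({\mathcal N})$ error in $L^1$, the source term $P_\pm^{-1}{\mathbb F}$ is $-\A_\pm(0)\,(0,F)$, which takes values in the range of $\A_\pm(0)$. Each slow coordinate of $Y$ therefore solves
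\[
Y_j'=\kappa_j\,Y_j+h_1+h_2\,,\qquad \|h_1\|_{L^1}\le C{\mathcal N}\,,\qquad |h_2|_0\le C\,|\lambda|\,{\mathcal N}\,.
\]
By Young's inequality, $\|Y_j\|_{L^\infty}+|\lambda|\,\|Y_j\|_{L^2}$ is $O({\mathcal N})$ for incoming $j$, and $O({\mathcal N}+|X(0)|)$ for outgoing $j$. The hyperbolic block obeys the corresponding bounds in $L^2\cap L^\infty$. The second component of $X$ is bounded by a constant times the hyperbolic block, plus $|\lambda|\sum_j|Y_j|$, plus $\e^{-c|x|}\,|Y|$. We obtain
\[
|W'|_0\le C\,({\mathcal N}+|X(0)|)\,,\qquad {\rm dist}\,(X(0),{\mathbb E}_\pm(\lambda))\le C{\mathcal N}\,.
\]
It remains to check that ${\mathbb E}_+(0)\cap{\mathbb E}_-(0)=\{0\}$. An element of this space gives a solution to $\cL W=0$ such that $W'$ decays and $W(\pm\infty)$ belongs to the complexification of $E^\pm$. By Assumption \ref{A3} (ii), $W'=\alpha\,\bar u'$ for some $\alpha\in\C$, and so $\alpha\,[u]=W(+\infty)-W(-\infty)$. By Assumption \ref{A3} (iii), $\alpha$ and $W(\pm\infty)$ vanish. Hence $W=0$.
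\end{proof}

\section{Proof of Theorem \ref{thm2}. The Navier-Stokes equations}\label{sec5}

System \eqref{NS} has the form \eqref{system}, with $B={\rm diag}(0,\nu)$. The profile solves
\[
\bar{\sf w}'=-s\,\bar\tau'\,,\qquad -s\,\nu(\bar\tau)\,\bar\tau'=s^2\,(\bar\tau-\tau_-)+p(\bar\tau)-p(\tau_-)\,.
\]
By the convexity of $p$, we have $\bar\tau'>0$, and the convergence at $\pm\infty$ is exponential. We set ${\sf c}:=(-p'(\bar\tau))^{1/2}$ and $\bar\nu:=\nu(\bar\tau)$. The characteristic speeds at $u_\pm$ are $-s-{\sf c}_\pm$ and $-s+{\sf c}_\pm$, with ${\sf c}_+<s<{\sf c}_-$, so Assumption \ref{A1} holds with $\ell=2$. We have $E^+=\{0\}$ and $E^-=\R\,(1,{\sf c}_-)$, while $[u]=[\tau]\,(1,-s)$, so Assumption \ref{A3} (iii) holds. Moreover $\beta_j^\pm=\nu(\tau_\pm)/2>0$. Local existence and continuation in $H^1$, with $\partial_x^2{\sf w}\in L^2$, are classical, see \cite{Kan,MN85}.

Section \ref{sec3} uses nothing else, except in Proposition \ref{prop2} and Lemma \ref{lemreg}. We prove these two statements with the effective velocity, as used in \cite{VY,HH}. Below we write $b:={\sf c}^2-s\,\bar\nu'$.

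\subsection{The linear estimate}

For $W=(\Phi,\Upsilon)$ and $\partial:=\partial_t-s\,\partial_x$, the equation $(\partial_t-\cL)\,W=\Sigma$ reads
\[
\partial\Phi=\partial_x\Upsilon+\Sigma_1\,,\qquad \partial\Upsilon=b\,\partial_x\Phi+\bar\nu\,\partial_x^2\Upsilon+\Sigma_2\,.
\]
In terms of $\Psi:=\Upsilon-\bar\nu\,\partial_x\Phi$, it becomes
\[
\partial\Phi=\partial_x\Psi+\partial_x(\bar\nu\,\partial_x\Phi)+\Sigma_1\,,\qquad \partial\Psi={\sf c}^2\,\partial_x\Phi+\Sigma_2-\bar\nu\,\partial_x\Sigma_1\,.
\]
With the weight $\omega:=1+\alpha\,\chi_+$, $\alpha>0$, we get
\begin{multline*}
\frac12\frac{\dd}{\dd t}\int\omega\,(\Phi^2+{\sf c}^{-2}\Psi^2)+\frac s2\int\big(\omega'\,\Phi^2+(\omega\,{\sf c}^{-2})'\,\Psi^2\big)+\int\omega\,\bar\nu\,(\partial_x\Phi)^2\\
=-\int\omega'\,\Phi\,(\Psi+\bar\nu\,\partial_x\Phi)+\int\omega\,\big(\Sigma_1\,\Phi+{\sf c}^{-2}\,(\Sigma_2-\bar\nu\,\partial_x\Sigma_1)\,\Psi\big)\,.
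\end{multline*}
Since $p''>0$, we have $({\sf c}^{-2})'\ge c\,\bar\tau'>0$. For small $\alpha$, the first term on the right is thus absorbed on the left. The dissipation then controls $\|\partial_x\Phi\|$, $\|\phi^{1/2}\,\Phi\|$ and $\|(\bar\tau')^{1/2}\,\Psi\|$. By Poincar\'e's inequality and the definition of $\Psi$, it controls $\|(\bar\tau')^{1/2}\,W\|$ as well. Next, multiplying the equations for $(\Phi,\Upsilon)$ by $({\sf c}^2\Phi,\Upsilon)$ gives
\[
\frac12\frac{\dd}{\dd t}\int({\sf c}^2\Phi^2+\Upsilon^2)+\int\bar\nu\,(\partial_x\Upsilon)^2\le C\int\bar\tau'\,|W|\,(|W|+|\partial_xW|)+\int({\sf c}^2\,\Sigma_1\,\Phi+\Sigma_2\,\Upsilon)\,.
\]
We add a small multiple of this inequality to the previous identity. The resulting dissipation controls ${\mathcal D}^2$, where
\[
{\mathcal D}:=\|\partial_xW\|+\|\langle x\rangle^{-2}\,W\|\le C\,\big(\|\partial_xW\|+\|(\bar\tau')^{1/2}\,W\|\big)\,.
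\]
In the source terms we replace $\Psi$ by $\Upsilon-\bar\nu\,\partial_x\Phi$. We integrate by parts those in which $\partial_xF$ or $\partial_x\Sigma_1$ multiplies an undifferentiated component of $W$. All coefficients have exponentially decaying derivatives, so the source terms are bounded by $C\,{\mathcal D}\,(\|\langle x\rangle^2G\|+\|F\|+\|\Sigma\|_1)$. The initial energy is $O(|W(0)|_1^2)$, and Proposition \ref{prop2} follows.

\subsection{The derivatives of the remainder}

The first component of $\cH$ reduces to that of $\dot\delta\,(\rho+v)$. With $\partial_\delta:=\partial_t-(s+\dot\delta)\,\partial_x$, the remainder $z=(z_1,z_2)$ therefore solves
\[
\partial_\delta z_1=\partial_xz_2+h_1\,,\qquad \partial_\delta z_2=\partial_x(b\,z_1+\bar\nu\,\partial_xz_2)+h_2\,,
\]
where $h_1$ is the first component of $\dot\delta\,\partial_x(\bar u+\rho+\Theta^++\Theta^-)-(\partial_t-L)(\Theta^++\Theta^-)$. By \eqref{LTheta} and Lemma \ref{lemrho}, we have $\|h_1\|_1+\|h_2\|\le C\,(\cX+\mu^2)$. The function $\psi:=z_2-\bar\nu\,\partial_xz_1$ solves the damped transport equation
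\[
\partial_\delta\psi+\frac{{\sf c}^2}{\bar\nu}\,\psi=\frac{{\sf c}^2}{\bar\nu}\,z_2+b'\,z_1+\bar\nu'\,(\partial_xz_2+\dot\delta\,\partial_xz_1)+h_2-\bar\nu\,\partial_xh_1\,.
\]
Its speed does not depend on $x$, so
\[
\sup|\psi|_0+\|\psi\|\le C\,\big(|v_0|_1+\|z\|+\|\partial_xz_2\|+\cX+\mu^2\big)\,.
\]
Multiplying the equation for $z_2$ by $-\partial_x^2z_2$ gives
\[
\sup|\partial_xz_2|_0+\|\partial_x^2z_2\|\le C\,\big(|v_0|_1+\|z\|+\|\psi\|+\|\partial_xz_2\|+\cX+\mu^2\big)\,.
\]
The term $\|\partial_xz_2\|$ is absorbed by means of $\|\partial_xz_2\|^2\le\|z\|\,\|\partial_x^2z_2\|$. The equations then bound $\|\partial_tz\|$, and $\sup|z|_0$ is estimated as before. This proves Lemma \ref{lemreg} for \eqref{NS}, and with it Theorem \ref{thm2}.

\end{document}
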